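\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}

\begin{document}

\title{Restricted projections with several parameters and jets of cinematic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

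\begin{abstract}
We prove projection theorems for smooth, possibly nonlinear, families of maps of any rank and with any number of parameters. The bounds depend only on a graded module, the symbol of the family. We obtain the following results.
\begin{itemize}
\item We find the sharp lower bound for the Hausdorff dimension of the $j$-jets, at almost every point, of a cinematic family of maps from $\RR^p$ to $\RR^q$. This extends the restricted projection theorem of Gan, Guo and Wang from curves to smooth manifolds of any dimension.
\item We determine the symbols that force the conclusion of Marstrand's theorem.
\item For sets of equal Hausdorff and packing dimension, we find the sharp bound for every symbol.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Marstrand \cite{Marstrand} showed that almost every orthogonal projection of a planar Borel set has the largest possible Hausdorff dimension. The restricted projection problem asks what remains true when the projections range over a proper submanifold of the Grassmannian (see \cite[\S 4]{Falconer}). For a nondegenerate curve of directions in $\RR^3$ and a Borel set $E$, F\"assler and Orponen \cite{FO} conjectured that
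\begin{enumerate}
\item almost every projection of $E$ to one of these lines has dimension $\min\{\dim E,1\}$;
\item almost every projection of $E$ along one of these lines has dimension $\min\{\dim E,2\}$.
\end{enumerate}
Following work of K\"aenm\"aki, Orponen and Venieri \cite{KOV}, the first statement was proved in \cite{PYZ, GGM} and the second in \cite{G6}. Gan, Guo and Wang \cite{GGW} then proved the corresponding statement for projections to the osculating spaces of any order of a smooth nondegenerate curve in $\RR^n$.

With several parameters, the dimension can drop. Lin \cite{Lin} and B\'enard and He \cite{BH} meet such drops in homogeneous dynamics and work with subcritical estimates instead. Ohm \cite{Ohm} and Liu \cite{Liu} treat certain families with several parameters that have rank one or corank one. In this paper, we find the sharp analogue of the theorem of Gan, Guo and Wang for any number of parameters and any order of osculation. We do not assume that the family is linear or algebraic.

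Throughout, $\dim$ denotes Hausdorff dimension, $\dim_P$ denotes packing dimension and $\Theta=[0,1]^p$. A set $X\subset C^{d+1}(\Theta,\RR^q)$ is a {\em cinematic family of order $d$} if there is a constant $C_0$ such that the difference $z$ of any two members satisfies
$$|D^{d+1}z(\theta)|\leq C_0\sum_{e=0}^d|D^ez(\theta)|\qquad\mbox{for all }\theta\in\Theta.$$
We give $X$ the $C^d$ metric. This is a version, with one more derivative, of the condition used for functions of one variable in \cite{PYZ, ZahlMax}.

Consider the vector spaces of polynomial maps $\RR^p\to\RR^q$ of degree at most $d$ that are graded by degree and closed under differentiation. For an integer $s$, let $\Phi(s)$ be the least dimension of the part of degree at most $j$ of such a space of dimension $s$. Extend $\Phi$ by linear interpolation.

\medskip

\noindent{\bf Theorem \ref{thm-jets}.}
{\it Let $X$ be a Borel cinematic family of order $d$ and let $0\leq j<d$. Then for almost every $\theta\in\Theta$, the set of $j$-jets at $\theta$ of members of $X$ has dimension at least $\Phi(\dim X)$. This bound is sharp for all $p,q,d,j$ and every value of $\dim X$.}

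\medskip

When $p=q=1$, we have $\Phi(s)=\min\{s,j+1\}$, and the linear case is the theorem of \cite{GGW}. For $j=0$, the statement is a sliced form of a lower bound for a union of graphs. Such bounds are due to Pramanik, Yang and Zahl \cite{PYZ} and Zahl \cite{ZahlMax} when $p=q=1$, and to Zahl \cite{ZahlLines} and Gan \cite{Gan} for families of affine maps. Several of these papers also prove maximal inequalities or exceptional set estimates, which we do not recover. For surfaces, our theorem takes the following form.

\medskip

\noindent{\bf Corollary \ref{cor-osculating}.}
{\it Let $\gamma:[0,1]^2\to\RR^n$ be a smooth map whose derivatives of orders $0,\dots,d$ span $\RR^n$ at every point. Let $0\leq j<d$ and let $P_\theta$ be the orthogonal projection to the span of the derivatives of orders $0,\dots,j$ at $\theta$. Then for every Borel set $E\subset\RR^n$ and almost every $\theta$,
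$$\dim P_\theta E\geq\max_{1\leq a\leq j+1}\ \min\left\{\dim E-(a-1)(d-j),\ a(j+1)-\binom a2\right\}.$$}

\medskip

These statements are special cases of results on horizontal families. Let $V=V_1\oplus\cdots\oplus V_m$ be an orthogonal sum of nonzero Euclidean spaces. A {\em symbol} assigns to each $\theta\in\Theta$ commuting endomorphisms $A_\theta(\xi)$ of $V$, linear in $\xi\in\RR^p$ and Lipschitz in $\theta$, that map $V_l$ to $V_{l+1}$. Here $V_0=V_{m+1}=0$. A {\em horizontal family} with this symbol is a set $X$ of $C^1$ maps $\Theta\to V$ such that the difference $z=(z_1,\dots,z_m)$ of any two members satisfies
\begin{equation}\label{eqn-horizontal}
|\partial_\xi z_l(\theta)-A_\theta(\xi)z_{l-1}(\theta)|\leq C_0|\xi|\sum_{l'\geq l}|z_{l'}(\theta)|
\end{equation}
for all $l$, $\theta$ and $\xi$. By Gronwall's inequality, evaluation at any point identifies $X$ with a subset of $V$, and these identifications are bi-Lipschitz equivalent. We always assume that the subset is Borel.

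Fix $1\leq k<m$ and set
$$\pi_\theta(x)=(x_{k+1}(\theta),\dots,x_m(\theta)).$$
For a subspace $U\subset V$, let $\cA_\theta U$ be the sum of the spaces $A_\theta(\xi)U$.

\medskip

\noindent{\bf Theorem \ref{thm-Borel}.}
{\it Let $a_1,\dots,a_m$ be nonnegative integers with $a_l\geq1$ for $l\leq k$. Assume that $\dim\cA_\theta U\geq a_{l+1}$ for every $\theta$, every $l<m$ and every subspace $U\subset V_l$ of dimension $a_l$. Then for every horizontal family $X$ and almost every $\theta$,
$$\dim\pi_\theta X\geq\min\Big\{\dim X-\sum_{l\leq k}(a_l-1),\ \sum_{l>k}a_l\Big\}.$$}

\medskip

Theorem \ref{thm-Borel} also identifies the symbols for which the dimension never drops (Corollary \ref{cor-Marstrand}).

A {\em submodule} is a graded subspace $M=\bigoplus M_l$ such that $\cA_\theta M\subset M$ for some $\theta$. For an integer $s$, let $\Phi(s)$ be the minimum of $\dim M_{>k}$ over the submodules of dimension $s$, and interpolate linearly. For the symbol of a cinematic family, this is the function defined earlier.

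\medskip

\noindent{\bf Theorem \ref{thm-regular}.}
{\it Let $X$ be a horizontal family with $\dim X=\dim_PX$. Then $\dim\pi_\theta X\geq\Phi(\dim X)$ for almost every $\theta$.}

\medskip

This bound is attained for every constant symbol. Here and above, sharpness refers to the class of all families with the given symbol, and an individual family may satisfy a better bound. We remove the hypothesis $\dim X=\dim_PX$ only for the nested symbols of \S\ref{sec-Applications}, which include those of cinematic families.

Our proofs do not use decoupling. We record the masses of boxes with sides $\delta^{r_1},\dots,\delta^{r_m}$ in a single function $f(r_1,\dots,r_m)$, an analogue of the branching functions of Keleti and Shmerkin \cite{KS}. An entropy argument constrains $f$ at the indices where $r_{l+1}-r_l$ is largest. A minimum principle then compares the box that describes $\pi_\theta$ with a ball. We use the broad--narrow dichotomy of Bourgain and Guth \cite{BG} and Christ's method of iterated flows \cite{Christ}. As in Guth's proof of the multilinear Kakeya inequality \cite{Guth}, we fix directions once and use them at many scales. The proof of Theorem \ref{thm-regular} also draws on local entropy averages \cite{HS} and on Hochman's notions of concentration and saturation \cite{Hochman}.

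\subsection*{Organization of the paper} Section \ref{sec-Prelim} contains examples of horizontal families and the construction of the function $f$. The entropy estimate is proved in \S\ref{sec-Chain}. We deduce Theorems \ref{thm-Borel} and \ref{thm-regular} from it in \S\ref{sec-Main}. Jets and osculating spaces are treated in \S\ref{sec-Applications}.

\section{Preliminaries}\label{sec-Prelim}

\subsection{Preliminaries on horizontal families} Three examples will be relevant.

\begin{example}\label{ex-cinematic}
Let $X$ be a cinematic family of order $d$. Let $m=d+1$, let $V_l$ be the space of homogeneous polynomial maps $\RR^p\to\RR^q$ of degree $d+1-l$ and let $A(\xi)=\partial_\xi$. Replace each member of $X$ by the map that sends $\theta$ to its Taylor polynomial of degree $d$ at $\theta$. The left side of (\ref{eqn-horizontal}) vanishes for $l\geq2$, and for $l=1$ the inequality is the cinematic condition. If $k=d-j$, then $\pi_\theta$ is the $j$-jet at $\theta$.
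\end{example}

\begin{example}
Let $F_1(\theta)\subset\cdots\subset F_m(\theta)=\RR^n$ be a smooth family of flags such that derivatives of sections of $F_l$ lie in $F_{l+1}$. Choose smoothly varying isomorphisms $g(\theta):\RR^n\to V$ that take $F_l(\theta)$ to $V_{\leq l}$. Then $(\partial_\xi g)g^{-1}$ raises degrees by at most one. Let $A_\theta(\xi)$ be its part of degree one. These maps commute, by the degree two part of the identity $(\partial_\xi\partial_{\xi'}g)g^{-1}=(\partial_{\xi'}\partial_\xi g)g^{-1}$. For a Borel set $E\subset\RR^n$, the maps $\theta\mapsto g(\theta)x$ with $x\in E$ form a horizontal family, and $\pi_\theta$ is the projection along $F_k(\theta)$.
\end{example}

Every submodule belongs to a complete flag of submodules. Hence $\Phi$ is nondecreasing and $1$-Lipschitz. In particular, for every submodule $M$,
\begin{equation}\label{eqn-Phi}
\Phi(s)\leq\max\{\dim M_{>k},\ s-\dim M_{\leq k}\}.
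\end{equation}

\begin{example}\label{ex-sharp}
Let $A$ be a constant symbol and let $E\subset V$ be Borel. The maps $\theta\mapsto\exp(A(\theta))v$ with $v\in E$ form a horizontal family $X$. Write $s=e+\beta$ with $e$ an integer and $0\leq\beta\leq1$, and let $C\subset\RR$ be a compact set of Hausdorff and packing dimension $\beta$. If $\Phi(e+1)=\Phi(e)$, let $E$ be a copy of $\RR^e\times C$ in a minimizing submodule of dimension $e+1$. Otherwise, let $E=M+Cv$, where $M$ is a minimizing submodule of dimension $e$ and $v\notin M$. In both cases $\dim X=\dim_PX=s$ and $\dim\pi_\theta X\leq\Phi(s)$ for every $\theta$.
\end{example}

\begin{notation}
Let $n=\dim V$ and fix an orthonormal basis of each $V_l$. Let $\be_1,\dots,\be_m$ be the standard basis of $\RR^m$, let $\one=\sum_l\be_l$ and let $\bu_k=\sum_{l>k}\be_l$. For $\br\in\RR^m$ and $0<\delta<1$, the map $\delta^{-\br}$ multiplies $V_l$ by $\delta^{-r_l}$. The {\em gaps} of $\br$ are the numbers $r_{l+1}-r_l$, and the {\em gaps from $i$ to $j$} are those with $i\leq l<j$. We call $\br$ {\em $\tau$-admissible} if all of its gaps lie in $[0,\tau]$.

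Let $\cQ_\tau$ be the partition of $\Theta$ into dyadic cubes with side in $(\delta^\tau/2,\delta^\tau]$. We write $\cQ_\tau(\theta)$ for the cube containing $\theta$ and $\theta_R$ for the center of a cube $R$. Implicit constants never depend on $\delta$.
\end{notation}

\begin{lemma}\label{lem-transport}
Let $\br$ be $\tau$-admissible, let $x,x'\in X$ and set $y=\delta^{-\br}(x-x')$. Suppose that $\xi=\delta^{-\tau}(\theta'-\theta)$ is $O(1)$.
\begin{enumerate}
\item We have $y(\theta')=y(\theta)+O(|\xi||y(\theta)|)$.
\item Suppose that $0\leq\kappa\leq\tau$, the gaps from $i$ to $j$ equal $\tau$ and the other gaps are at most $\tau-\kappa$. Then in the components $i,\dots,j$,
$$y(\theta')=\exp(A_\theta(\xi))\big(y_i(\theta)+\cdots+y_j(\theta)\big)+O(\delta^\kappa|y(\theta)|).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Parameterize the segment from $\theta$ to $\theta'$ by $[0,1]$. Since $\br$ is nondecreasing and the symbol is Lipschitz, (\ref{eqn-horizontal}) gives
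$$\dot y_l=\delta^{\tau-(r_l-r_{l-1})}A_\theta(\xi)y_{l-1}+O(\delta^\tau|\xi||y|)$$
along the segment. Gronwall's inequality gives (1). In the situation of (2), we obtain $\dot y_i=O(\delta^\kappa|y|)$ and $\dot y_l=A_\theta(\xi)y_{l-1}+O(\delta^\kappa|y|)$ for $i<l\leq j$. Integrating these equations in order gives (2).
\end{proof}

\subsection{Samples and profiles} Let $B(x,\theta,\br)$ be the set of $x'\in X$ such that $|x'_l(\theta)-x_l(\theta)|\leq\delta^{r_l}$ for all $l$.

\begin{definition}
A {\em sample} is a sequence of tuples $(\delta,X,\mu,S)$ with $\delta\to0$. Here $X$ is a horizontal family with the given symbol and constant $C_0$, $\mu$ is a measure on $X$ with total mass $0<\|\mu\|<\infty$, and $S\subset X\times\Theta$ is Borel. We require the following.
\begin{enumerate}
\item $(\mu\times\Leb)(S)\geq\delta^{o(1)}\|\mu\|$.
\item The projections of the sets $S$ to $\Theta$ shrink to a point $\theta_*$.
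\item There is a Lipschitz function $f:\RR^m\to\RR$, the {\em profile}, such that
$$\mu(B(x,\theta,\br))=\delta^{f(\br)+o(1)}$$
uniformly for $(x,\theta)\in S$ and locally uniformly in $\br$.
\end{enumerate}
We write $\cA=\cA_{\theta_*}$. A {\em refinement} is obtained by passing to a subsequence and replacing $S$ by a subset of relative measure $\delta^{o(1)}$. It has the same profile.
\end{definition}

A profile is nondecreasing in each variable.

\begin{lemma}\label{lem-existence}
Let $X$ be a horizontal family. Suppose that $\dim\pi_\theta X<\gamma$ for a set of $\theta$ of positive outer measure. Then there is a sample whose profile satisfies
$$f(\bu_k)\leq\gamma\qquad\mbox{and}\qquad\rho\dim X\leq f(\rho\one)\leq\rho\dim_PX\quad\mbox{for }0\leq\rho\leq1.$$
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. By Frostman's lemma, a compact subset of $X$ of diameter at most $1$ carries a probability measure $\mu$ with lower local dimension at least $\dim X-\epsilon$. Its upper local dimension is at most $\dim_PX$ almost everywhere. For $\theta$ as in the statement, $(\pi_\theta)_*\mu$ has lower local dimension less than $\gamma$ almost everywhere (see \cite[Chapter 10]{FalconerBook}). Thus the Borel set of pairs $(x,\theta)$ for which this happens at $\pi_\theta x$ has positive measure. By Egorov's theorem, it has a subset of positive measure on which the two bounds for the local dimensions of $\mu$ hold uniformly.

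By the Borel--Cantelli lemma, there are arbitrarily large $\nu$ such that, with $\delta=2^{-\nu}$, the pairs in this subset satisfying
$$\mu\{x':|\pi_\theta x'-\pi_\theta x|\leq\delta\}\geq\delta^\gamma$$
form a set $S$ of measure at least $\nu^{-2}$. Let $\epsilon\to0$ and let $\nu\to\infty$ sufficiently fast.

Write $\mu(B(x,\theta,\br))=\delta^{\varphi(\br)}$. The function $\varphi$ depends on $(x,\theta)$, is nondecreasing and vanishes at $-\one$ for small $\delta$. Let $\br\leq\br'$. Partitioning $V$ into small boxes of shape $\delta^{\br'}$ shows that for every $\theta$,
$$\int\frac{\mu(B(x,\theta,\br))}{\mu(B(x,\theta,\br'))}\,d\mu(x)=O\big(\delta^{-n|\br'-\br|}\big).$$
Hence, for any $\eta>0$, we have $\varphi(\br')\leq\varphi(\br)+n|\br'-\br|+\eta$ outside a set of measure $O(\delta^\eta)$. Such a set is negligible in $S$. Now pigeonhole the position of $\theta$ and the values of $\varphi$ at finitely many rational points, and let the number of points and the precision increase slowly. Along a subsequence, $\varphi$ converges at rational points to a Lipschitz function $f$, uniformly on the remaining sets. By monotonicity, the convergence is locally uniform. The stated inequalities follow from the choice of $S$ and the continuity of $f$.
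\end{proof}

A {\em $(\theta,\br)$-tile} is the preimage of a unit lattice cube under $x\mapsto\delta^{-\br}x(\theta)$. Let $S_\theta$ be the fiber of $S$ over $\theta$, and for a cube $R$ let $S_R=\bigcup_{\theta\in R}S_\theta$.

\begin{lemma}\label{lem-count}
Fix a sample and let $\br\leq\br'$.
\begin{enumerate}
\item At most $\|\mu\|\delta^{-f(\br)-o(1)}$ of the $(\theta,\br)$-tiles meet $S_\theta$. Each of them has measure at most $\delta^{f(\br)-o(1)}$, and its intersection with $S_\theta$ is covered by $\delta^{f(\br)-f(\br')-o(1)}$ of the $(\theta,\br')$-tiles.
\item If $\br$ and $\br'$ are $\tau$-admissible and $R\in\cQ_\tau$, the same statements hold with $\theta_R$ and $S_R$ in place of $\theta$ and $S_\theta$.
\end{enumerate}
Moreover, $f$ is submodular: $f(\br)+f(\br')\geq f(\br\vee\br')+f(\br\wedge\br')$ for all $\br,\br'$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.
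\end{lemma}

\begin{proof}
Since $f$ is continuous, dilating a box centered at a point of $S$ by a constant changes its measure by a factor $\delta^{o(1)}$. A tile containing $x\in S_\theta$ lies in a constant dilate of $B(x,\theta,\br)$. If we choose one such point in each tile, then the resulting boxes have bounded overlap. These two remarks prove (1). In (2), the boxes $B(x,\theta,\br)$ and $B(x,\theta_R,\br)$ lie in constant dilates of each other by Lemma \ref{lem-transport} (1), so the same proof applies.

Choose $\theta$ with $\mu(S_\theta)\geq\delta^{o(1)}\|\mu\|$ and choose $x\in S_\theta$ at random according to $\mu$. By (1), the $(\theta,\br)$-tile of $x$ has Shannon entropy $\log\|\mu\|+(f(\br)+o(1))\log(1/\delta)$. Up to boundedly many choices, the tiles for $\br$ and $\br'$ together determine the tile for $\br\vee\br'$, and each of them determines the tile for $\br\wedge\br'$. The last assertion therefore follows from the submodularity of entropy.
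\end{proof}

By Lemma \ref{lem-count} (1), at least half of the points $(x,\theta)\in S$ lie in a $(\theta,\br)$-tile in which $S_\theta$ has measure at least $\delta^{f(\br)+o(1)}$. We call such tiles {\em heavy}.

\begin{definition}
A sample is {\em $w$-flat at $(\br,i)$} with exponent $t>0$ if the following holds for every $\theta$ and every $(\theta,\br)$-tile. The vectors $\delta^{-r_i}x_i(\theta)$, for $x\in S_\theta$ in the tile, lie within $O(\delta^t)$ of an affine subspace of $V_i$ of dimension at most $w$.

Let $U\subset V_i$ be a subspace of dimension $a\geq1$. A {\em frame at $(\br,i)$ with limit $U$} consists of a random tuple $\omega=(\theta,x^0,\dots,x^a)$ for each $\delta$ with the following properties.
\begin{enumerate}
\item Each $(x^\alpha,\theta)$ lies in $S$, and its law is at most $\delta^{-o(1)}\|\mu\|^{-1}\mu\times\Leb$.
\item The points $x^0,\dots,x^a$ lie in one $(\theta,\br)$-tile.
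\item The vectors $w_\alpha=\delta^{-r_i}(x^\alpha_i-x^0_i)(\theta)$ satisfy $|w_1\wedge\cdots\wedge w_a|\geq\delta^{o(1)}$ and their span tends to $U$, both uniformly in $\omega$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-frame}
\begin{enumerate}
\item If a sample is $w$-flat at $(\br,i)$ with exponent $t$, then $f(\br+h\be_i)-f(\br)\leq wh$ for $0<h\leq t$.
\item If no refinement is $(a-1)$-flat at $(\br,i)$, then along a subsequence there is a frame at $(\br,i)$ whose limit has dimension $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the part of $S_\theta$ in a heavy tile is covered by $O(\delta^{-wh})$ of the $(\theta,\br+h\be_i)$-tiles. The claim follows by comparing measures.

For (2), choose $(x^0,\theta)$ at random in $S$. Then choose $x^1,\dots,x^a$ independently in the intersection of $S_\theta$ with the tile of $x^0$. All the pairs $(x^\alpha,\theta)$ have the same law. Suppose that for some $t>0$, the event $|w_1\wedge\cdots\wedge w_a|<\delta^{at}$ has probability at least $1/2$ along a subsequence. Then for some $\alpha$, with probability at least $1/(2a)$, the vector $w_\alpha$ is within $\delta^t$ of the span of $w_1,\dots,w_{\alpha-1}$. Given $\theta$ and the tile, $x^\alpha$ is independent of the earlier points. Choosing the best affine subspace for each $\theta$ and tile, among those in a finite $\delta^t$-net, gives an $(a-1)$-flat refinement. This contradicts the hypothesis.

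Hence $|w_1\wedge\cdots\wedge w_a|\geq\delta^{o(1)}$ with probability at least $1/2$. Condition on this event and on the position of the span up to a slowly decreasing error, and pass to a subsequence.
\end{proof}

\section{Entropy argument}\label{sec-Chain}

We now show that a frame in $V_i$ forces the sample to spread out in the later summands. Fix a sample, indices $i<j$ and a nondecreasing vector $\br$ whose gaps from $i$ to $j$ all equal $\tau$. Set
$$\bv=\sum_{l=i}^j(l-i)\be_l.$$
The gaps of $\br-t\bv$ from $i$ to $j$ equal $\tau-t$. Assume that there is a frame at $(\br,i)$ with limit $U$, and let $a=\dim U$.

\begin{definition}
A collection $Z$ of subspaces $Z_l\subset V_l$, for $i<l\leq j$, is {\em visible} if no nonzero vector in $Z_l$ is orthogonal to $\cA^{l-i}U$. Its {\em weight} is $Q(Z)=\sum_l(l-i)\dim Z_l$. For $h>0$, a {\em $Z$-slab} is a set
$$\{y\in V:\ |P_{Z'_l}(y_l-c_l)|\leq\delta^{(l-i)h}\mbox{ for }i<l\leq j\},$$
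where $c\in V$, $P_{Z'_l}$ is the orthogonal projection to $Z_l'$, and $Z'_l$ is within $o(1)$ of $Z_l$. The error $o(1)$ is uniform over the slabs under consideration.
\end{definition}

We need van der Corput's lemma in several variables \cite[Proposition 2.1]{SW}.

\begin{fact}\label{fact-vdC}
Let $g$ be a real polynomial on $\RR^p$ of degree at most $m$ with no constant term, and let $\|g\|$ be the sum of the absolute values of its coefficients. Then the integral of $e^{\sqrt{-1}g}$ over any cube contained in a fixed ball is $O(\|g\|^{-1/m})$.
\end{fact}

\begin{proposition}\label{prop-chain}
There is a constant $C_1$, depending only on $m$ and $n$, with the following property. Let $h>0$ and let $T\subset[mh,\tau-mh]$ be a finite $h$-separated set. For every $t\in T$, let $Z^t$ be a visible collection, let $\beta_t\in\RR$ and assume the following.
\begin{enumerate}
\item The gaps of $\br-t\bv$ other than those from $i$ to $j$ are at most $\tau-t-mh$.
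\item For every $R\in\cQ_{\tau-t+h}$, the intersection of
$$\{\delta^{-(\br-t\bv)}x(\theta_R):x\in S_R\}$$
with any unit cube is covered by $\delta^{-\beta_th-o(1)}$ of the $Z^t$-slabs.
\end{enumerate}
Then $\sum_{t\in T}(Q(Z^t)-\beta_t)\leq C_1$.
\end{proposition}

\begin{proof}
Write $\lambda=\log(1/\delta)$ and let $H$ denote Shannon entropy.

\textbf{Step 1:} We fix the directions. Condition the frame on the most likely cube of side $\delta^{mh}$ containing $(w_1,\dots,w_a)$. This event has probability at least $\delta^{n^2mh+o(1)}$. From now on, $\omega$ has the conditioned law. There are nonrandom bounded vectors $d_1,\dots,d_a\in V_i$, depending on $\delta$, such that $w_\alpha=d_\alpha+O(\delta^{mh})$. Choosing them among the values of the $w_\alpha$, we have $|d_1\wedge\cdots\wedge d_a|\geq\delta^{o(1)}$ and their span tends to $U$.

For $0\leq\alpha\leq a$, set
$$\Gamma_\alpha(\sigma)=\log\#\cQ_\sigma-H(\cQ_\sigma(\theta)\mid x^\alpha),\qquad\Delta_\alpha(\sigma)=\Gamma_\alpha(\sigma+mh)-\Gamma_\alpha(\sigma).$$
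The function $\Gamma_\alpha$ is nonnegative and nondecreasing. It is bounded by the relative entropy of the law of $(x^\alpha,\theta)$ with respect to $\|\mu\|^{-1}\mu\times\Leb$, hence by $(n^2mh+o(1))\lambda$. The intervals $[\tau-t,\tau-t+mh)$ for $t\in T$ split into $m$ families of disjoint intervals. Therefore
\begin{equation}\label{eqn-deficit}
\sum_{t\in T}\Delta_\alpha(\tau-t)\leq(n^2m^2h+o(1))\lambda.
\end{equation}

\textbf{Step 2:} We construct a Markov chain. Fix $t\in T$, and write $\sigma=\tau-t$ and $Z=Z^t$. Let $N=2amn+1$. Choose $\alpha(1),\dots,\alpha(N)$ so that $\alpha(\nu)=0$ for odd $\nu$ and each of $1,\dots,a$ occurs for exactly $mn$ even values of $\nu$.

Define $\omega_\nu=(\theta_\nu,x^0_\nu,\dots,x^a_\nu)$ for $0\leq\nu\leq N$ as follows. The tuple $\omega_0$ has the law of $\omega$. Given the earlier tuples, $\omega_\nu$ has the law of $\omega$ conditioned on
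$$x^{\alpha(\nu)}=x^{\alpha(\nu)}_{\nu-1}\qquad\mbox{and}\qquad\cQ_\sigma(\theta)=\cQ_\sigma(\theta_{\nu-1}).$$
Every $\omega_\nu$ has the law of $\omega$, and all the $\theta_\nu$ lie in the cube $\cQ_\sigma(\theta_0)$. Let $R_\nu=\cQ_{\sigma+mh}(\theta_\nu)$, and let $J$ be the number of cubes of $\cQ_{\sigma+mh}$ in a cube of $\cQ_\sigma$. By the chain rule,
\begin{equation}\label{eqn-lower}
H(R_1,\dots,R_N\mid\omega_0)\geq\sum_{\nu=1}^NH(R_\nu\mid\omega_0,\dots,\omega_{\nu-1})=N\log J-\sum_{\nu=1}^N\Delta_{\alpha(\nu)}(\sigma).
\end{equation}

\textbf{Step 3:} We compute the displacement. The point $x^0_\nu$ does not change at odd steps, so
$$x^0_N-x^0_0=\sum_{\nu\ {\rm even}}\Big(\big(x^{\alpha(\nu)}_{\nu-1}-x^0_{\nu-1}\big)-\big(x^{\alpha(\nu)}_\nu-x^0_\nu\big)\Big)=\sum_{\nu=1}^{N-1}(-1)^{\nu+1}\big(x^{\alpha'(\nu)}_\nu-x^0_\nu\big),$$
where $\alpha'(\nu)=\alpha(2\lceil\nu/2\rceil)$.

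The vector $\delta^{-(\br-t\bv)}(x^\alpha_\nu-x^0_\nu)(\theta_\nu)$ is bounded. Its $i$th component is $d_\alpha+O(\delta^{mh})$, and its components $i+1,\dots,j$ are $O(\delta^t)$, where $t\geq mh$. Let $R=\cQ_{\sigma+h}(\theta_N)$. We apply Lemma \ref{lem-transport} with $\kappa=mh$ to move each term from $\theta_\nu$ to $\theta_R$. Since $A_{\theta_\nu}=A_{\theta_0}+O(\delta^\sigma)$, we find that
$$Y=\delta^{-(\br-t\bv)}(x^0_N-x^0_0)(\theta_R)$$
is bounded and agrees in the components $i,\dots,j$, up to $O(\delta^{mh})$, with
$$\Psi(\theta_1,\dots,\theta_{N-1})=\sum_{\nu=1}^{N-1}(-1)^{\nu+1}\exp\big(A_{\theta_0}(\delta^{-\sigma}(\theta_R-\theta_\nu))\big)d_{\alpha'(\nu)}.$$

\textbf{Step 4:} We show that $\Psi$ does not concentrate on slabs. Fix $\omega_0$ and $R$. In this step only, let $\theta_1,\dots,\theta_{N-1}$ be independent and uniform in $\cQ_\sigma(\theta_0)$. Let $Z'=\bigoplus Z'_l$ be the subspace associated with a $Z$-slab.

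Since the maps $A_{\theta_*}(\xi)$ commute, the vectors $A_{\theta_*}(\xi)^{l-i}u$ with $u\in U$ span $\cA^{l-i}U$. By visibility, for every unit vector $\zeta\in\bigoplus Z_l$ there is a unit vector $u\in U$ such that the polynomial $\langle\zeta,\exp(A_{\theta_*}(\xi))u\rangle$ in $\xi$ is nonzero. By compactness, $u$ can be chosen so that the norm of this polynomial is bounded below. The bound persists under small perturbations of $Z$, $U$ and $\theta_*$. A unit vector in the span of the $d_\alpha$ is a combination of them with coefficients at most $\delta^{-o(1)}$. Consequently, for every $\zeta\in Z'$ there is an $\alpha$ such that
$$\big\|\langle\zeta,\exp(A_{\theta_0}(\xi))d_\alpha\rangle\big\|\geq\delta^{o(1)}|\zeta|.$$
This polynomial has no constant term, because $\zeta$ is orthogonal to $V_i$.

The vector $d_\alpha$ occurs in $2mn$ of the independent summands of $\Psi$. By Fact \ref{fact-vdC}, the characteristic function of $P_{Z'}\Psi$ is bounded by $\min\{1,\delta^{-o(1)}|\zeta|^{-2n}\}$. Hence $P_{Z'}\Psi$ has a density bounded by $\delta^{-o(1)}$. It follows that $\Psi$ lies in a constant dilate of a given $Z$-slab with probability at most $\delta^{Q(Z)h-o(1)}$.

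\textbf{Step 5:} We count the possible chains. Since $x^0_N\in S_R$ and $Y$ is bounded, hypothesis (2) places $Y$ in one of $\delta^{-\beta_th-o(1)}$ slabs determined by $\omega_0$ and $R$. The cube $R_N$ determines $R$, and $\Psi$ varies by $O(\delta^{mh})$ on $R_1\times\cdots\times R_{N-1}$. Thus $\Psi$ maps this entire product into a constant dilate of one of the slabs. By Step 4, given $\omega_0$, the tuple $(R_1,\dots,R_N)$ takes at most $J^N\delta^{(Q(Z)-\beta_t)h-o(1)}$ values. Comparing with (\ref{eqn-lower}), we obtain
$$(Q(Z^t)-\beta_t)h\lambda\leq\sum_{\nu=1}^N\Delta_{\alpha(\nu)}(\tau-t)+o(\lambda).$$
Sum over $t\in T$ and apply (\ref{eqn-deficit}). The proposition follows with $C_1=(2mn^2+1)n^2m^2$.
\end{proof}

\begin{corollary}\label{cor-gain}
Suppose that the gaps of $\br$ other than those from $i$ to $j$ are strictly less than $\tau$, and that $\tau>0$. Then for all sufficiently small $\eta>0$,
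$$f(\br)-f(\br-\eta\bv)\geq\eta\sum_{l=i}^j(l-i)\dim\cA^{l-i}U.$$
\end{corollary}

\begin{proof}
Choose $\eta<\tau$ so that the other gaps of $\br-\eta\bv$ are less than $\tau-\eta$. For a large integer $L$, let $h=\eta/L$ and $T=\{mh,(m+1)h,\dots,Lh\}$. Take $Z_l=\cA^{l-i}U$ for every $t$. By Lemma \ref{lem-count} (2), the hypotheses of Proposition \ref{prop-chain} hold with
$$\beta_th=f(\br-(t-h)\bv)-f(\br-t\bv).$$
The sum of these numbers telescopes, so
$$f(\br-(m-1)h\bv)-f(\br-\eta\bv)\geq(L-m+1)hQ(Z)-C_1h.$$
Now let $L\to\infty$.
\end{proof}

\section{Projection theorems}\label{sec-Main}

We first treat arbitrary Borel sets. Corollary \ref{cor-gain} requires the largest gaps to be consecutive. We arrange this by minimizing only over vectors whose gaps are {\em unimodal}, that is, nondecreasing up to some index and nonincreasing afterwards.

\begin{theorem}\label{thm-Borel}
Let $a_1,\dots,a_m$ be nonnegative integers with $a_l\geq1$ for $l\leq k$. Assume that $\dim\cA_\theta U\geq a_{l+1}$ for every $\theta$, every $l<m$ and every subspace $U\subset V_l$ of dimension $a_l$. Then for every horizontal family $X$ and almost every $\theta$,
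$$\dim\pi_\theta X\geq\min\Big\{\dim X-\sum_{l\leq k}(a_l-1),\ \sum_{l>k}a_l\Big\}.$$
\end{theorem}

\begin{proof}
Let $s=\dim X$. By Lemma \ref{lem-existence}, it suffices to prove the same lower bound for $f(\bu_k)$, where $f$ is a profile with $f(\rho\one)\geq s\rho$ for $0\leq\rho\leq1$. Fix $0<\epsilon<1$ and define $\bb\in\RR^m$ by
$$b_l=\begin{cases}a_l-1+\epsilon&\mbox{for }l\leq k\\ a_l-\epsilon&\mbox{for }l>k.\end{cases}$$
Thus $a_l-1<b_l<a_l$ for every $l$. Let $\cD$ be the set of nondecreasing vectors in $[0,1]^m$ with unimodal gaps. It is compact and contains $\bu_k$. Let $\br$ minimize $f(\br)-\bb\cdot\br$ on $\cD$. We claim that $\br$ is a multiple of $\one$.

Otherwise, the largest gap $\tau$ of $\br$ is positive. By unimodality, the gaps equal to $\tau$ are exactly those from $i$ to $j$, for some $i<j$. For small $\eta>0$, both $\br+\eta\be_i$ and $\br-\eta\bv$ lie in $\cD$. Indeed, the first move decreases the first of the largest gaps and increases the gap before it. The second move decreases all the largest gaps equally and increases the gap after them. Neither move destroys unimodality or leaves $[0,1]^m$. By minimality,
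\begin{equation}\label{eqn-min}
f(\br+\eta\be_i)-f(\br)\geq b_i\eta\qquad\mbox{and}\qquad f(\br)-f(\br-\eta\bv)\leq\eta\sum_{l=i}^j(l-i)b_l.
\end{equation}

If $a_i=0$, then the hypothesis applied to $U=0$ gives $a_l=0$, hence $b_l<0$, for all $l\geq i$. The second inequality in (\ref{eqn-min}) then contradicts the monotonicity of $f$.

Suppose that $a_i\geq1$. Since $b_i>a_i-1$, the first inequality in (\ref{eqn-min}) and Lemma \ref{lem-frame} (1) show that no refinement is $(a_i-1)$-flat at $(\br,i)$. By Lemma \ref{lem-frame} (2), there is a frame whose limit $U$ has dimension $a_i$. The hypothesis gives $\dim\cA^{l-i}U\geq a_l>b_l$ for $l\geq i$. Corollary \ref{cor-gain} now contradicts the second inequality in (\ref{eqn-min}). This proves the claim.

Hence $\br=\rho\one$ for some $0\leq\rho\leq1$, and
$$f(\bu_k)\geq f(\rho\one)+\bb\cdot(\bu_k-\rho\one)\geq\rho\Big(s-\sum_{l\leq k}b_l\Big)+(1-\rho)\sum_{l>k}b_l.$$
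The right side is at least $\min\{s-\sum_{l\leq k}b_l,\ \sum_{l>k}b_l\}$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

This argument keeps track only of the dimensions of subspaces. When the profile is linear, we can keep track of the subspaces themselves.

\begin{proposition}\label{prop-linear}
Suppose that a sample has profile $f(\br)=\bb\cdot\br$ for all nondecreasing $\br$. Then there are subspaces $W_l\subset V_l$, with $W_0=0$, such that for every $l$
$$\cA W_{l-1}\subset W_l\qquad\mbox{and}\qquad\dim\cA W_{l-1}\leq b_l\leq\dim W_l.$$
\end{proposition}

\begin{proof}
Choose an integer $L$ such that $L(\lfloor b_l\rfloor+1-b_l)>C_1$ for every $l$. In particular, $L>C_1$. Let $\Sigma_l$ be a set of $L$ points in the interval $(l,l+0.1)$. For $\rho\in\Sigma_l$, let $\br(l,\rho)$ be the vector whose first $l$ entries are $\rho$ and whose other entries are $l+1.2$.

Treat the pairs $(l,\rho)$ one at a time. Let $w$ be the least integer such that some refinement is $w$-flat at $(\br(l,\rho),l)$, and pass to such a refinement. After refining again, the directions of the affine subspaces converge uniformly to a $w$-dimensional subspace $W(l,\rho)\subset V_l$. Later refinements preserve both the flatness and the minimality of $w$. By Lemma \ref{lem-frame}, $b_l\leq\dim W(l,\rho)$. By the same lemma, if $w\geq1$, every later refinement has a subsequence with a frame at $(\br(l,\rho),l)$ whose limit has dimension $w$. Flatness forces this limit to be $W(l,\rho)$.

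Fix $0<h<0.1/m$ that is smaller than all the exponents of flatness and such that every $\Sigma_l$ is $h$-separated. Given $l\geq2$, $\rho\in\Sigma_{l-1}$ and $\rho'\in\Sigma_l$, let $\br'$ be obtained from $\br(l-1,\rho)$ by lowering the $l$th entry to $\rho'$. Its largest gap is $\sigma=\rho'-\rho>0.9$, and its other gaps are less than $0.2$. We claim that after a refinement the following holds.

\smallskip
\noindent $(*)$ For every $R\in\cQ_{\sigma+h}$ and every unit cube, the $l$th components of the points of $\{\delta^{-\br'}x(\theta_R):x\in S_R\}$ in the cube lie within $O(\delta^h)$ of boundedly many affine subspaces whose directions tend to $W(l,\rho')$.
\smallskip

Let $\br^*=\br(l,\rho')$. Then $\br'\leq\br^*$, the two vectors have the same $l$th entry, and adding $h\be_l$ to either one increases $f$ by $b_lh$. For $R\in\cQ_{\sigma+h}$, a {\em cell} is the product of a $(\theta_R,\br')$-tile with $R$. A {\em subcell} is the product of a $(\theta_R,\br'+h\be_l)$-tile with $R$. By Lemma \ref{lem-count} (2), the subcells in which $S$ has measure at least $\delta^{f(\br')+b_lh+o(1)}\Leb(R)$ contain a subset $S'\subset S$ of relative measure at least $1/2$. Let $S''\subset S'$ consist of the points whose $(\theta,\br^*)$-tile is heavy for $S'$.

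In each cell $C$ that meets $S''$, choose a point $(x,\theta)\in S''$. Consider the points of $S'_\theta$ in the $(\theta,\br^*)$-tile of $x$. By Lemma \ref{lem-count} (1), they meet at least $\delta^{-b_lh+o(1)}$ of the $(\theta,\br^*+h\be_l)$-tiles. By flatness, their normalized $l$th components lie within $O(\delta^h)$ of one affine subspace. Their differences from $x$, normalized by $\delta^{-\br'}$, are bounded. By Lemma \ref{lem-transport} (1), these differences change by $O(\delta^h)$ when $\theta$ is replaced by $\theta_R$. Hence the points meet at least $\delta^{-b_lh+o(1)}$ of the subcells that define $S'$.

Let $S^C$ be the part of $S$ in these subcells. Its measure is at least $\delta^{f(\br')+o(1)}\Leb(R)$, which is at least $\delta^{o(1)}$ times the measure of $C$. It lies in the cells at bounded distance from $C$. Its normalized $l$th components at $\theta_R$ lie within $O(\delta^h)$ of a translate of the affine subspace. The sets $S^C$ have bounded overlap, so their union is a refinement satisfying $(*)$. We carry out this refinement for all $l$, $\rho$ and $\rho'$.

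We now choose $\rho_l\in\Sigma_l$ inductively and set $W_l=W(l,\rho_l)$. The choice of $\rho_1$ is arbitrary, and so is the choice of $\rho_l$ when $W_{l-1}=0$. Otherwise, there is a frame at $(\br(l-1,\rho_{l-1}),l-1)$ with limit $W_{l-1}$. We apply Proposition \ref{prop-chain} twice, with $i=l-1$, $j=l$ and $T=\{l+0.2-\rho':\rho'\in\Sigma_l\}$.

First, take $Z_l=\cA W_{l-1}$. By Lemma \ref{lem-count} (2), we may take $\beta_t=b_l$. Then $L(\dim\cA W_{l-1}-b_l)\leq C_1$, so $\dim\cA W_{l-1}\leq b_l$ by the choice of $L$.

Second, suppose that no $W(l,\rho')$ contains $\cA W_{l-1}$. For each $\rho'$, take $Z_l$ to be a line that is orthogonal to $W(l,\rho')$ but not to $\cA W_{l-1}$. By $(*)$, we may take $\beta_t=0$. Then $L\leq C_1$, a contradiction. Hence some $\rho_l\in\Sigma_l$ satisfies $\cA W_{l-1}\subset W(l,\rho_l)$.
\end{proof}

Linear profiles arise by magnifying a profile at a typical point of the diagonal.

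\begin{lemma}\label{lem-tangent}
Let $f$ be a profile with $f(\rho\one)=s\rho$ for $0\leq\rho\leq1$. Then there is a profile that equals $\bb\cdot\br$ for nondecreasing $\br$, where $\sum_lb_l=s$ and $\sum_{l>k}b_l\leq f(\bu_k)$.
\end{lemma}

\begin{proof}
For $1\leq l<m$ and an interval $I=[\rho,\rho']\subset[0,1]$, set
$$F_l(I)=f(\rho\one+|I|\bu_l)-f(\rho\one).$$
Then $0\leq F_l(I)=O(|I|)$. By submodularity, $F_l(I\cup I')\geq F_l(I)+F_l(I')$ for adjacent intervals. Hence the infimum of $\sum F_l(I')$ over the finite partitions of $I$ into intervals $I'$ is additive in $I$. It has the form $\int_I\beta_l$ for a bounded function $\beta_l$.

The difference $D_l(I)=F_l(I)-\int_I\beta_l$ is nonnegative and superadditive, and its sum over a suitable partition of $[0,1]$ is arbitrarily small. By the Vitali covering lemma, $D_l(I)=o(|I|)$ as $I$ shrinks to $\rho$, for almost every $\rho$. Since $\int_0^1\beta_k\leq f(\bu_k)$, we can choose $\rho\in(0,1)$ with this property for every $l$, such that $\rho$ is a Lebesgue point of every $\beta_l$ and $\beta_k(\rho)\leq f(\bu_k)$.

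For $\eta>0$, replace $\delta$ by $\delta^\eta$, multiply the members of $X$ by $\delta^{-\rho}$ and multiply $\mu$ by $\delta^{-s\rho}$. This preserves (\ref{eqn-horizontal}) and gives a sample with profile $(f(\rho\one+\eta\br)-s\rho)/\eta$. Along a sequence $\eta\to0$, these profiles converge locally uniformly to a function $g$. By a diagonal argument, $g$ is a profile. By the choice of $\rho$,
\begin{equation}\label{eqn-step}
g(c\one+y\bu_l)=sc+\beta_l(\rho)y\qquad\mbox{for }c\in\RR,\ y\geq0.
\end{equation}

It remains to show that $g$ is linear on nondecreasing vectors $\br$. Consider the increase in $g$ when the entries after the $l$th are all raised from $r_l$ to $r_{l+1}$. By submodularity, this increase is a nonincreasing function of the first $l$ entries. By (\ref{eqn-step}), it equals $\beta_l(\rho)(r_{l+1}-r_l)$ when those entries are all $r_1$ and when they are all $r_l$. Hence it has the same value when they are $r_1,\dots,r_l$. Summing over $l$ gives $g(\br)=sr_1+\sum_l\beta_l(\rho)(r_{l+1}-r_l)$.
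\end{proof}

\begin{theorem}\label{thm-regular}
Let $X$ be a horizontal family with $\dim X=\dim_PX$. Then $\dim\pi_\theta X\geq\Phi(\dim X)$ for almost every $\theta$.
\end{theorem}

\begin{proof}
Let $s=\dim X$ and suppose that the conclusion fails. By Lemmas \ref{lem-existence} and \ref{lem-tangent}, there is a sample as in Proposition \ref{prop-linear} with $\sum_lb_l=s$ and $\beta=\sum_{l>k}b_l<\Phi(s)$. With the subspaces $W_l$ from that proposition,
$$M=W_1\oplus\cdots\oplus W_k\oplus\cA W_k\oplus\cdots\oplus\cA^{m-k}W_k$$
is a submodule. We have $\dim M_{\leq k}\geq s-\beta$. For $l>k$ we have $M_l\subset\cA W_{l-1}$, so $\dim M_{>k}\leq\beta$. By (\ref{eqn-Phi}), $\Phi(s)\leq\beta$, which is a contradiction.
\end{proof}

\section{Applications}\label{sec-Applications}

We now describe cases in which Theorem \ref{thm-Borel} is sharp. Throughout this section the symbol is constant, as it is for every cinematic family.

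\begin{corollary}\label{cor-Marstrand}
The following conditions on a symbol are equivalent.
\begin{enumerate}
\item For every horizontal family $X$ with this symbol and almost every $\theta$,
$$\dim\pi_\theta X=\min\{\dim X,\dim V_{>k}\}.$$
\item Every submodule $M$ with $M_{\leq k}\neq0$ contains $V_{>k}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $M$ violates (2), then the family of Example \ref{ex-sharp} with $E=M$ violates (1). Conversely, apply (2) to the submodule generated by a nonzero vector $v\in V_l$ with $l\leq k$. We see that $\cA v\neq0$, and that $\cA^ev=V_{k+e}$ for all $e\geq1$ when $l=k$. Hence Theorem \ref{thm-Borel} applies with $a_l=1$ for $l\leq k$ and $a_l=\dim V_l$ for $l>k$. The reverse inequality holds because $\pi_\theta$ is Lipschitz.
\end{proof}

We call a symbol {\em nested} if each $V_l$ has a complete flag $0=W_l^0\subset W_l^1\subset\cdots\subset V_l$ with the following two properties. Each $\cA W_l^c$ is a member of the flag of $V_{l+1}$, and $\dim\cA U\geq\dim\cA W_l^c$ for every subspace $U\subset V_l$ of dimension $c$.

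\begin{proposition}\label{prop-nested}
If the symbol is nested, then $\dim\pi_\theta X\geq\Phi(\dim X)$ for every horizontal family $X$ and almost every $\theta$.
\end{proposition}

\begin{proof}
For $0\leq c\leq\dim V_k$, define a submodule $M^c$ as follows. For $l\geq k$, let $M^c_l=\cA^{l-k}W_k^c$. For $l<k$, let $M^c_l$ be the largest member of the flag of $V_l$ that $\cA$ maps into $M^c_{l+1}$. These submodules increase with $c$. Let $s=\dim X$.

If $s\leq\dim M^0$, then $\Phi(s)=0$. If $s\geq\dim M^c$ for $c=\dim V_k$, then $M^c$ contains $V_{\leq k}$ and (\ref{eqn-Phi}) gives $\Phi(s)\leq s-\dim V_{\leq k}$. This is a lower bound for $\dim\pi_\theta X$ for every $\theta$, because $X$ embeds in $V_{\leq k}\times\pi_\theta X$.

In the remaining case, $\dim M^c\leq s\leq\dim M^{c+1}$ for some $c$. Let $a_l=\dim M^c_l+1$ for $l\leq k$ and $a_l=\dim M^{c+1}_l$ for $l>k$. The hypothesis of Theorem \ref{thm-Borel} holds for $l\geq k$ because the members of the flags minimize $\dim\cA U$. For $l<k$, it follows from this and the maximality of $M^c_l$. Hence, for almost every $\theta$,
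\begin{equation}\label{eqn-nested}
\dim\pi_\theta X\geq\min\{s-\dim M^c_{\leq k},\ \dim M^{c+1}_{>k}\}.
\end{equation}
By (\ref{eqn-Phi}) applied to $M^c$ and $M^{c+1}$, both terms are at least $\Phi(s)$.
\end{proof}

Let $P=\RR[\xi_1,\dots,\xi_p]$ and $F=P^q$. Order the monomials in the graded piece $F_e$ first by their position in $P^q$ and then lexicographically with $\xi_1>\cdots>\xi_p$. A {\em lexicographic segment} is the span of some number of the largest monomials. We use the following theorem of Macaulay \cite{Macaulay}, which Hulett \cite{Hulett} extended to $q>1$.

\begin{fact}\label{fact-Macaulay}
Let $W\subset F_{e-1}$ be a subspace and let $L$ be the lexicographic segment of the same dimension. Then $P_1L$ is contained in the lexicographic segment of $F_e$ of dimension $\dim P_1W$.
\end{fact}

\begin{theorem}\label{thm-jets}
Let $X$ be a Borel cinematic family of order $d$ and let $0\leq j<d$. Then for almost every $\theta\in\Theta$, the set of $j$-jets at $\theta$ of members of $X$ has dimension at least $\Phi(\dim X)$. This bound is sharp for all $p,q,d,j$ and every value of $\dim X$.
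\end{theorem}

\begin{proof}
The families in Example \ref{ex-sharp} consist of polynomial maps of degree at most $d$, so they are cinematic and the bound cannot be improved. By Proposition \ref{prop-nested}, it suffices to show that the symbol in Example \ref{ex-cinematic} is nested.

Differentiation identifies the space of homogeneous maps of degree $e$ with the dual of $F_e$, and partial derivatives are adjoint to multiplication by the variables. Thus, for $W\subset F_e$,
$$\cA(W^\perp)=(W:P_1)^\perp,\qquad\mbox{where }(W:P_1)=\{u\in F_{e-1}:P_1u\subset W\}.$$
We take the flags formed by the annihilators of lexicographic segments. If $L$ is a lexicographic segment, then $(L:P_1)$ is spanned by the monomials $u$ with $\xi_pu\in L$, so it is again a lexicographic segment.

Suppose that $\dim W=\dim L$, and let $L'$ be the lexicographic segment of dimension $\dim(W:P_1)$. Since $P_1(W:P_1)\subset W$, Fact \ref{fact-Macaulay} gives $P_1L'\subset L$. Hence $\dim(W:P_1)\leq\dim(L:P_1)$. Equivalently, $\dim\cA(W^\perp)\geq\dim\cA(L^\perp)$.
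\end{proof}

The function $\Phi$ can be read off from (\ref{eqn-nested}), where we write $a=c+1$.

\begin{example}\label{ex-formulas}
If $p=1$, then $\cA$ maps $V_l$ isomorphically to $V_{l+1}$ for $l<m$. Hence $\dim M^c_l=c$ for all $l$, and
$$\Phi(s)=\max_{1\leq a\leq q}\ \min\{s-(a-1)(d-j),\ a(j+1)\}.$$
If $p=2$ and $q=1$, then the $c$-dimensional member of the flag in degree $e$ is spanned by $\theta_2^e,\theta_1\theta_2^{e-1},\dots,\theta_1^{c-1}\theta_2^{e-c+1}$. Its derivatives span a space of dimension $\min\{c,e\}$. For $c\leq j+1$, the part of $M^c$ of degree $e$ therefore has dimension $\min\{c,e+1\}$, and $M^{j+1}$ contains all polynomials of degree at most $j$. Hence
$$\Phi(s)=\max_{1\leq a\leq j+1}\ \min\left\{s-(a-1)(d-j),\ a(j+1)-\binom a2\right\}.$$
For instance, let $d=3$ and $j=1$. Then $\Phi(s)=\min\{s,2\}$ for $s\leq4$ and $\Phi(s)=\min\{s-2,3\}$ for $s\geq4$. The value $\Phi(4)=2$ is attained by the cubic polynomials in $\theta_2$ alone.
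\end{example}

\begin{corollary}\label{cor-osculating}
Let $\gamma:[0,1]^2\to\RR^n$ be a smooth map whose derivatives of orders $0,\dots,d$ span $\RR^n$ at every point. Let $0\leq j<d$ and let $P_\theta$ be the orthogonal projection to the span of the derivatives of orders $0,\dots,j$ at $\theta$. Then for every Borel set $E\subset\RR^n$ and almost every $\theta$,
$$\dim P_\theta E\geq\max_{1\leq a\leq j+1}\ \min\left\{\dim E-(a-1)(d-j),\ a(j+1)-\binom a2\right\}.$$
\end{corollary}

\begin{proof}
By the spanning hypothesis and compactness, the $d$-jet of the function $\theta\mapsto\langle x,\gamma(\theta)\rangle$ has norm comparable to $|x|$ at every point. Hence these functions, for $x\in E$, form a cinematic family of order $d$ that is bi-Lipschitz equivalent to $E$. The $j$-jet at $\theta$ is a linear function of $P_\theta x$. Theorem \ref{thm-jets} and Example \ref{ex-formulas} give the bound.
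\end{proof}

The same proof applies to smooth maps $\gamma:[0,1]^p\to\RR^n$ for every $p$ and gives $\dim P_\theta E\geq\Phi(\dim E)$ for almost every $\theta$. When the coordinates of $\gamma$ are the monomials of degree at most $d$, there are sets $E$ of every dimension for which equality holds.

\begin{thebibliography}{99}

\bibitem{BH} T. B\'enard and W. He, {\em Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem{BG} J. Bourgain and L. Guth, {\em Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. {\bf 21} (2011).

\bibitem{Christ} M. Christ, {\em Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998).

\bibitem{FalconerBook} K. J. Falconer, {\em Techniques in fractal geometry}, Wiley, 1997.

\bibitem{Falconer} K. J. Falconer, {\em Seventy years of fractal projections}, arXiv:2602.22002.

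\bibitem{FO} K. F\"assler and T. Orponen, {\em On restricted families of projections in $\RR^3$}, Proc. London Math. Soc. {\bf 109} (2014).

\bibitem{Gan} S. Gan, {\em Hausdorff dimension of unions of $k$-planes}, preprint, 2023.

\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague and H. Wang, {\em On restricted projections to planes in $\RR^3$}, preprint, 2022.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, {\em A restricted projection problem for fractal sets in $\RR^n$}, arXiv:2211.09508.

\bibitem{GGM} S. Gan, L. Guth and D. Maldague, {\em An exceptional set estimate for restricted projections to lines in $\RR^3$}, J. Geom. Anal. {\bf 34} (2024).

\bibitem{Guth} L. Guth, {\em A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. {\bf 158} (2015).

\bibitem{Hochman} M. Hochman, {\em On self-similar sets with overlaps and inverse theorems for entropy in $\RR^d$}, preprint, 2015.

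\bibitem{HS} M. Hochman and P. Shmerkin, {\em Local entropy averages and projections of fractal measures}, Ann. of Math. {\bf 175} (2012).

\bibitem{Hulett} H. Hulett, {\em A generalization of Macaulay's theorem}, Comm. Algebra {\bf 23} (1995).

\bibitem{KOV} A. K\"aenm\"aki, T. Orponen and L. Venieri, {\em A Marstrand-type restricted projection theorem in $\RR^3$}, preprint, 2017.

\bibitem{KS} T. Keleti and P. Shmerkin, {\em New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. {\bf 29} (2019).

\bibitem{Lin} Z. Lin, {\em Quadratic forms of signature $(2,2)$ or $(3,1)$ I: effective equidistribution in quotients of $\mathrm{SL}_4(\RR)$}, arXiv:2508.06705.

\bibitem{Liu} J. Liu, {\em Restricted projections to hyperplanes in $\RR^n$}, arXiv:2604.14662.

\bibitem{Macaulay} F. S. Macaulay, {\em Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. {\bf 26} (1927).

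\bibitem{Marstrand} J. M. Marstrand, {\em Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. {\bf 4} (1954).

\bibitem{Ohm} K. W. Ohm, {\em Projection theorems and isometries of hyperbolic spaces}, arXiv:2305.12302.

\bibitem{PYZ} M. Pramanik, T. Yang and J. Zahl, {\em A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\RR^3$}, preprint, 2022.

\bibitem{SW} E. M. Stein and S. Wainger, {\em Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. {\bf 8} (2001).

\bibitem{ZahlLines} J. Zahl, {\em Unions of lines in $\RR^n$}, Mathematika {\bf 69} (2023).

\bibitem{ZahlMax} J. Zahl, {\em On maximal functions associated to families of curves in the plane}, preprint, 2023.

\end{thebibliography}

\end{document}
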